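\documentclass[11pt]{article}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage[round]{natbib}
\usepackage{amsmath,amssymb,amsthm}
\let\set\mathbb
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}

\title{Weighted Walks in the Orthant:\\ Finite Groups and D-Finiteness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  We classify the small step orthant models with a finite group, in every dimension and for
  arbitrary complex multiplicities. The group is finite as soon as any two of its generators
  generate a finite group, and all such models are built from three explicit families.
  For nondegenerate models with nonnegative multiplicities, we deduce that a D-finite
  generating function forces a finite group. The converse is true in the quarter plane, but we
  show that it fails in every dimension $d\geq3$.
\end{abstract}

\section{Introduction}

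We count lattice walks that start at the origin and stay in the orthant~$\set N^d$. Each
direction $m\in\{-1,0,1\}^d$ carries a multiplicity $a_m\in\set C$, and a walk is counted with
the product of the multiplicities of its steps. A model is thus described by its step
polynomial
\[
  S(x)=\sum_m a_m x^m,\qquad x^m=x_1^{m_1}\cdots x_d^{m_d}.
\]
Its generating function is $f(x,t)=\sum_{n,m}f_{m,n}x^mt^n$, where $f_{m,n}$ counts the walks
of length~$n$ that end at~$m$. We call $f$ D-finite if its partial derivatives span a finite
dimensional space over~$\set C(x,t)$. Equivalently, $f$ satisfies, in each variable, a linear
differential equation with polynomial coefficients.

Every model comes with a group $G$ generated by $d$ birational involutions
\citep{fayolle99,bousquet10}. For $d=2$, \cite{kauers15} determined the complex multiplicities
for which $G$ has order 4, 6, or~8, and showed that these models are D-finite. They also found
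three models with a group of order~10, which \cite{bernardi21} proved to be algebraic.
\cite{hardouin21} bounded the order of a finite group by~12. For nonnegative multiplicities,
\cite{elveyprice26} and \cite{dragovic26} showed that, up to rescaling, the models found by
Kauers and Yatchak are the only ones with a finite group. In this setting it is also known
that, trivial cases aside, $f$ is D-finite if and only if $G$ is finite; see \cite{kurkova12},
\cite{dreyfus24}, \cite{hardouin25} and the references given there.

Much less is known for $d\geq3$. \cite{bostan16} and \cite{bacher16} searched the octant
models with multiplicities in~$\{0,1\}$. They expected the models with an infinite group not
to be D-finite, and \cite{du16} confirmed this for many models with at most six steps. The
search also left 170 models with a finite group whose nature could not be decided. For
nonnegative multiplicities, \cite{gohier25} related $G$ to a reflection group, and
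\cite{elveyprice26} proved that the two are isomorphic when $G$ is finite. The latter authors
also classify the finite group models for $d=3$ under an additional Weyl chamber hypothesis,
and point out that under this hypothesis their method extends to any~$d$. We use their idea of
freezing all but two variables.

In the present paper we classify the models with a finite group for every~$d$, assuming neither
positivity nor the Weyl chamber hypothesis (Theorem~\ref{thm:class}). We then ask whether the
equivalence between finiteness and D-finiteness survives in higher dimensions. One half does:
for nondegenerate models with nonnegative multiplicities, D-finiteness implies that the group
is finite (Theorem~\ref{thm:inf}). The other half does not: one of the 170 models, with seven
steps and a group of order~12, is not D-finite, and it yields counterexamples for all $d\geq3$
(Theorem~\ref{thm:counter}). None of the proofs relies on a computer.

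\section{Models of Interest}

For the classification we take the multiplicities from an arbitrary algebraically closed
field~$\set K$ of characteristic zero. The \emph{steps} of a model are the $m$ with
$a_m\neq0$; the zero step is allowed. For each $i$ write
\[
  S=A_ix_i+B_i+C_ix_i^{-1}
\]
with $A_i,B_i,C_i$ free of~$x_i$. A model is \emph{interesting} if all $A_i$ and $C_i$ are
nonzero and the steps span~$\set Q^d$. We only consider interesting models.

For a nonempty set $I$ of variables, let $S_I$ be $S$ regarded as a model in these variables
alone, over the algebraic closure of the field of rational functions in the other variables.
Its steps are the projections of the steps of~$S$, so it is again interesting.

Two models are \emph{equivalent} if one is obtained from the other by permuting the variables,
by substitutions $x_i\mapsto\lambda_ix_i^{\pm1}$, and by replacing $S$ with $aS+b$, where
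$\lambda_i,a\neq0$. These operations preserve the group up to conjugation. We do not claim that
inverting a variable preserves the nature of the generating function.

\section{The Group of the Model}

Put $R_i=C_i/A_i$. The automorphism $\Phi_i$ of $\set K(x)$ sends $x_i$ to $R_i/x_i$ and fixes
the other variables, and $G=\langle\Phi_1,\dots,\Phi_d\rangle$. Since $x_i$ is quadratic over
the field generated by $S$ and the other variables, $\Phi_i$ is the only nontrivial
automorphism fixing that field.

Call $x_i$ and $x_j$ \emph{neighbours} if $R_i$ depends on $x_j$ and $R_j$ depends on~$x_i$.
This defines a graph on the variables, whose connected components we call \emph{blocks}.

\begin{lem}\label{lem:dep}
  (a) If $x_i\neq x_j$ are not neighbours, then $\Phi_j$ fixes $R_i$, $\Phi_i$ fixes $R_j$, and
  $\Phi_i\Phi_j=\Phi_j\Phi_i$.

  (b) A rational function that is fixed by $\Phi_j$ and depends on $x_j$ also depends on every
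  neighbour of~$x_j$.
\end{lem}
\begin{proof}
  (a) Say $R_j$ is free of~$x_i$. Then $\Phi_i$ fixes~$R_j$. Moreover $\Phi_j$ preserves the
  field of functions free of~$x_i$, so comparing coefficients of $x_i^{\pm1}$ in $\Phi_j(S)=S$
  shows that $\Phi_j$ fixes $A_i$ and~$C_i$. Commutativity follows.

  (b) Suppose $g(x_j)=g(R_j/x_j)$ is nonconstant in $x_j$ and $g$ is free of a variable~$z$.
  Differentiating with respect to $z$ gives $\partial R_j/\partial z=0$.
\end{proof}

By part~(a), $G$ is the direct product of the groups of the models $S_I$, where $I$ runs
through the blocks.

\section{Models in the Quarter Plane}\label{sec:plane}

Let $d=2$ and call the variables $x$ and~$y$. If they are not neighbours, then $G$ has order~4.
Suppose from now on that they are neighbours and that $\Phi_x\Phi_y$ has finite order~$n$. We
need to know the possible models over an arbitrary~$\set K$. Like \cite{hardouin21}, we use the
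elliptic surface of the model. Equation~\eqref{eq:height} below is a form of the height formula
of \cite{shioda90}.

\subsection{An Equation for the Fibres}

Consider a diagonal direction together with the two directions next to it. At least one of
these three is a step. Otherwise, after inverting variables, $a_{-1,-1}=a_{-1,0}=a_{0,-1}=0$.
Then $a_{-1,1}a_{1,-1}\neq0$, and $R_x$ and $R_y$ both have a double zero at~$0$. Applying
$\Phi_x$ and $\Phi_y$ alternately to $(x,y)=(\varepsilon,\varepsilon^2)$ produces coordinates of
orders $3,4,5,\dots$ in~$\varepsilon$, so $G$ would be infinite.

For $i,j=\pm1$, put $\ell_{i,j}=1$ if $a_{i,j}\neq0$. If $a_{i,j}=0$, put $\ell_{i,j}=2$ when
$a_{i,0}a_{0,j}\neq0$, and $\ell_{i,j}=3$ otherwise. Let
\[
  p=\ell_{1,-1}+\ell_{-1,1},\qquad q=\ell_{1,1}+\ell_{-1,-1}.
\]

The curves $\Gamma_s\colon xy(S-s)=0$ form a pencil of bidegree $(2,2)$ on
$\set P^1\times\set P^1$. The member $\Gamma_\infty$ is the square formed by the lines
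$x=0,\infty$ and $y=0,\infty$, and no other member contains a side of this square. All base
points lie on~$\Gamma_\infty$, which is smooth except at its corners. By the first paragraph, no
other member is singular at a corner. Hence the general member is smooth, of genus one, and
blowing up the base points gives an elliptic surface.

A fibre of this surface is the strict transform of $\Gamma_s$, together with exceptional curves
over those base points at which $\Gamma_s$ is singular. There are two cases. If the corner
belonging to $(i,j)$ is a base point, the general member meets the square there with
multiplicity~$\ell_{i,j}$, and a chain of $\ell_{i,j}-1$ curves is inserted between the two
sides. If $s\neq\infty$ and $\Gamma_s$ is singular at a base point, this point is a double root
in $\set K^*$ of one of $A_x,C_x,A_y,C_y$, and one curve is inserted. All inserted curves have
multiplicity one.

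Let $D$ be the pullback of the class of a vertical line minus that of a horizontal line, so that
$D^2=-2$. On the generic fibre, horizontal lines cut out the orbits of $\Phi_x$ and vertical
lines those of~$\Phi_y$. Thus $\Phi_x\Phi_y$ is the translation by~$\pm D$, and $nD$ is linearly
equivalent to a divisor supported on fibres. Numerically, then, $D=\sum_sD_s$ with a
$\set Q$-divisor $D_s$ supported on the fibre over~$s$. Writing $e_s=-D_s^2$, we obtain
\begin{equation}\label{eq:height}
  \sum_s e_s=2.
\end{equation}

The intersection form on the components $C$ of a fibre is semidefinite, so $e_s$ is determined
by the numbers $D_s\cdot C=D\cdot C$, and it is zero if they all vanish. For a reduced fibre the
intersection matrix is minus the Laplacian of the dual graph. In that case $e_s$ is the energy of
the electrical flow on this graph with unit resistances and sources~$D\cdot C$. Up to a common
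sign, $D\cdot C$ is $a-b$ for a curve of bidegree $(a,b)$, and it is $0$ for an exceptional curve.

For $s=\infty$ the graph is a cycle with four alternating sources $\pm1$, separated by arcs of
lengths~$\ell_{i,j}$. Therefore $e_\infty=pq/(p+q)$.

Another member can contribute only if it contains a horizontal or vertical line. A horizontal
line corresponds to a common root of $A_x$ and $C_x$ in~$\set K^*$. As $R_x$ is not constant, the
polynomials $yA_x$ and $yC_x$, of degree at most two, are not proportional. So there is at most
one such line, it has multiplicity one, and at most one of its two ends is a double root. The
same holds for vertical lines. If both lines exist, they meet in $(\set K^*)^2$ and so belong to
the same member. Hence $e:=\sum_{s\neq\infty}e_s$ is zero if there is no line, and otherwise it
comes from a single member of one of the following two kinds.
\begin{itemize}
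\item A line and a smooth irreducible curve meeting it with multiplicity two. Then $e=1/2$ if no
  curve is inserted, and $e=2/3$ if one is.
\item Two lines and an irreducible curve of bidegree $(1,1)$. The graph is a cycle of length 3,
  4, or 5 in which the lines are adjacent, and $e=2/3$, $3/4$, or~$4/5$. The value $4/5$ requires
  that both lines end in a double root.
\end{itemize}

\subsection{The Solutions}

We may assume $p\leq q$. With $2\leq p\leq q\leq6$, the solutions of $pq/(p+q)+e=2$ are
\[
  (p,q,e)=(3,6,0),\ (4,4,0),\ (3,3,\tfrac12),\ (2,6,\tfrac12),\ (2,4,\tfrac23),\ (2,3,\tfrac45).
\]

If $p\geq3$, two adjacent diagonal directions are missing, say $a_{1,1}=a_{1,-1}=0$. Then $A_x$ is
constant, and $xA_y$ and $xC_y$ have degree at most one and are not proportional. So there is no
line, and $e=0$. After possibly inverting~$y$ we have $a_{-1,1}a_{0,-1}\neq0$. Then
$\ell_{1,-1}+\ell_{-1,1}=3$, which forces $\ell_{1,1}=\ell_{-1,-1}=3$. The nonzero steps are
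therefore $(1,0),(-1,1),(0,-1)$, and $R_x/y$ and $R_y/x$ are constant.

If $p=2$, then $a_{1,-1}a_{-1,1}\neq0$, and up to symmetry $(\ell_{1,1},\ell_{-1,-1})$ is one of the
following.
\begin{itemize}
\item $(3,3)$. There is a line, say a horizontal one. Then $a_{1,0}a_{-1,0}\neq0$, hence
  $a_{0,1}=a_{0,-1}=0$, and $R_x/y$ and $R_y/x^2$ are constant.
\item $(2,2)$. There are no double roots in $\set K^*$, so $e=2/3$ requires both lines. Hence
  $R_x/y$ and $R_y/x$ are constant.
\item $(3,1)$, say with $a_{1,1}=a_{1,0}=0$. Since $A_x$ is a monomial, there is no horizontal
  line. Thus $e=2/3$ requires that the root $-\alpha$ of $A_y$ is a double root of~$C_y$.
\item $(2,1)$. Since $e=4/5$, the root $-\alpha$ of $A_y$ is a double root of $C_y$, and the root
  $-\beta$ of $A_x$ is a double root of~$C_x$. After rescaling to $\alpha=\beta=1$, this fixes the
  ratios of the multiplicities of all nonzero steps.
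\end{itemize}
With the notation
\[
  P(x,y)=x+y+\frac{1+x}y+\frac{1+y}x+\frac{1+x+y}{xy},
\]
we have proved the following.

\begin{thm}\label{thm:plane}
  Let $d=2$, let $x$ and $y$ be neighbours, and let $G$ be finite. After permuting and inverting
  variables, the model is of one of the following types.
  \begin{itemize}
  \item[(W)] $R_x/y$ is constant, and $R_y/x$ or $R_y/x^2$ is constant.
  \item[(T)] $S=(1+\alpha/x)\bigl(uy+v(x+\alpha)/y\bigr)+w/x+r$ with $\alpha uv\neq0$.
  \item[(P)] $S=uP(x/\alpha,y/\beta)+r$ with $\alpha\beta u\neq0$.
  \end{itemize}
\end{thm}

The parameters are rational functions of the multiplicities. In type~(P) we have
$R_x=\alpha^2(1+y/\beta)$ and $R_y=\beta^2(1+x/\alpha)$. In type~(T) we call $x$ the
\emph{head}, and we have
\begin{equation}\label{eq:T}
  A_x=\frac vy,\quad C_x=\alpha uy+w+\frac{\alpha^2v}y,\quad
  R_x=\alpha^2+\frac wvy+\frac{\alpha u}vy^2,\quad R_y=\frac vu(x+\alpha).
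\end{equation}
In particular, $R_x$ and $R_y$ never both have degree two when $G$ is finite.

\section{Models with Finite Group}

We return to arbitrary~$d$. Recall that a vector $\lambda\neq0$ is a \emph{minuscule weight} of a
root system if $\langle\lambda,\gamma^\vee\rangle\in\{-1,0,1\}$ for all roots~$\gamma$. The
irreducible reduced crystallographic root systems that have minuscule weights are those of types
$A,B,C,D,E_6,E_7$ \citep[Ch.~VIII, \S7.3]{bourbaki05}. The three types of
Theorem~\ref{thm:plane} extend to the following families.

\par\medskip\noindent
\begin{tabular}{@{}|p{.965\hsize}|@{}}\hline
  \rule{0pt}{1.2em}\textbf{Family W} ($d\geq1$). Take an irreducible reduced crystallographic
  root system of rank $d$, and any roots $\gamma_1,\dots,\gamma_d$ whose reflections generate its
  Weyl group~$W$. Then
  \[
    S=\sum_{\lambda\text{ minuscule}}c_\lambda\prod_{i=1}^d x_i^{\langle\lambda,\gamma_i^\vee\rangle},
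  \]
  where the $c_\lambda$ are constant on $W$-orbits and not all zero.\newline
  Group: $W$.\qquad Example: $xyz+1/x+1/y+1/z$.\\[3pt]\hline
  \rule{0pt}{1.2em}\textbf{Family T} ($d\geq2$). Take a tree on the vertices $0,\dots,d-1$,
  orient its edges, and label them $y_1,\dots,y_{d-1}$. Let $M_v$ be the product of the labels
  entering $v$ divided by the product of the labels leaving~$v$. Then, for any $c\in\set K$,
  \[
    S=\Bigl(1+\frac1x\Bigr)\bigl((1+x)M_0+M_1+\dots+M_{d-1}\bigr)+\frac cx.
  \]
  Group: $\mathfrak S_{d+1}$.\qquad Example: $(1+1/x)\bigl(y+z+(1+x)/(yz)\bigr)+c/x$.\\[3pt]\hline
  \rule{0pt}{1.2em}\textbf{Family P} ($d=2$). $S=P(x,y)$.\qquad
  Group: D10, the dihedral group of order~10.\\[3pt]\hline
\end{tabular}\par\medskip

When the $\gamma_i$ are simple roots, Family~W consists of the classical reflectable walks in a
Weyl chamber \citep{gessel92,biane92}. For $d=2$, Family~T corresponds to the families 2a, 2b,
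3a, 3b of \cite{kauers15}.

\begin{thm}\label{thm:class}
  For an interesting model in any dimension, the following are equivalent.
  \begin{enumerate}
  \item[(i)] The group $G$ is finite.
  \item[(ii)] Every product $\Phi_i\Phi_j$ has finite order.
  \item[(iii)] For every block $I$, the model $S_I$ is equivalent to a member of Family W, T, or~P.
  \end{enumerate}
  The finite groups that occur are exactly the direct products of copies of D10 and of Weyl groups
  of types $A,B,D,E_6,E_7$, with ranks adding up to~$d$. In each of them, all $\Phi_i\Phi_j$ have
  order at most~5.
\end{thm}

The parameters of one block may involve the variables of other blocks, as in
Section~\ref{sec:counter}. Once we have verified the groups in the table, Lemma~\ref{lem:dep}
shows that (iii) implies~(i), and sums of models in disjoint sets of variables realize all the
products. Since (i) trivially implies~(ii), it will then remain to deduce (iii) from~(ii).

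\subsection{The Groups of the Three Families}

In Family~W, the reflection in $\gamma_i$ induces a nontrivial monomial substitution that fixes
$S$ and all $x_j$ with $j\neq i$. It is therefore $\Phi_i$, and $G\cong W$. In Family~P, the
involutions are $x\mapsto(1+y)/x$ and $y\mapsto(1+x)/y$, and their product has order five; this is
the Lyness recurrence.

In Family~T, put $u_0=(1+x)M_0$, $u_v=M_v$ for $0<v<d$, and $u_d=(c+u_0+\dots+u_{d-1})/x$. Then
$u_0\cdots u_{d-1}=1+x$, and so
\[
  S=u_0+\dots+u_d,\qquad u_0\cdots u_d=u_0+\dots+u_d+c.
\]
Moreover, $y_j^{\pm1}$ is the product of the $u_v$ over the vertices that the edge $y_j$ separates
from~$0$. Hence the $u_v$ generate the field. Their relation is irreducible, being linear in $u_d$
with coprime coefficients, and it is symmetric. So $\mathfrak S_{d+1}$ acts faithfully on the field
by permuting the~$u_v$, and it fixes~$S$. The transposition of the two ends of the edge $y_j$ fixes
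all variables except~$y_j$, so it is~$\Phi_{y_j}$. The transposition $(0\ d)$ fixes all~$y_j$, so it
is~$\Phi_x$. These transpositions generate~$\mathfrak S_{d+1}$.

\subsection{The Edges of a Block}

Now assume~(ii). Replacing $S$ by $S_I$, we may assume that there is only one block. By
Theorem~\ref{thm:plane}, every pair of neighbours is of type (W), (T), or~(P), with parameters that
are rational functions of the other variables.

\begin{lem}\label{lem:const}
  For a pair of type (T) or (P), the parameters $\alpha$ and $\beta$ belong to~$\set K$.
\end{lem}
\begin{proof}
  By symmetry it suffices to treat~$\alpha$. In both types the coefficient of $1/y$ in $S$ has the
  form $v(x+\alpha)^2/x$ with $v\neq0$. Suppose $\alpha$ depends on a third variable $z$, and write
  $\alpha=g/h$ with coprime polynomials in~$z$. Both $zv$ and $zv\alpha^2$ are polynomials in $z$ of
  degree at most two. It follows that $\max(\deg g,\deg h)=1$ and $zv=ch^2$ with $c$ free of~$z$.
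  Thus
  \[
    (xyzS)|_{y=0}=c\,(hx+g)^2,
  \]
  where $hx+g$ is bilinear in $x,z$ with nonzero determinant.

  At $y=0$, the polynomials $yzA_x$ and $yzC_x$ specialize to $ch^2$ and~$cg^2$. As binary quadratic
  forms in $z$, these have a nonzero resultant. So the resultant is nonzero before specialization,
  and $R_x$ has degree two in~$z$. In the same way $R_z$ has degree two in~$x$. This contradicts
  Theorem~\ref{thm:plane} for the pair $x,z$.
\end{proof}

For a pair of type (P), it follows that $R_x$ and $R_y$ involve no third variable. Then $d=2$ and we
are in Family~P. We assume from now on that there is no such pair.

\begin{lem}\label{lem:head}
  At most one variable is the head of a pair. If $x$ is a head, then after inverting and rescaling
  variables, $S$ has the form (T) with $\alpha=1$ for every neighbour $y$ of $x$ simultaneously.
\end{lem}
\begin{proof}
  Let $x,y$ be in the form (T) with head~$x$, and let $z$ be another neighbour of~$x$. If the pair
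  $x,z$ were of type~(W), or of type~(T) with head~$z$, then by Lemma~\ref{lem:const} there would be
  a nonconstant $\rho\in\set K(z)$ with $R_x/\rho$ free of~$z$. This is impossible, because
  $R_x|_{y=0}=\alpha^2\in\set K^*$. So the pair is of type~(T) with head~$x$.

  Hence one of $A_x,C_x$ involves only one power of $z$, and the other involves both $z$ and~$1/z$.
  By~\eqref{eq:T}, every power of $z$ occurring in $A_x$ occurs in~$C_x$. So $A_x$ is the one with a
  single power, and the pair $x,z$ takes the form~(T), with some $\alpha'$, after inverting at
  most~$z$. Then $v=v'/z$ with $v'$ free of~$z$. The coefficient of $1/(yz)$ in $S$ equals both
  $v'(x+\alpha)^2/x$ and $v'(x+\alpha')^2/x$. Thus $\alpha'=\alpha$, and we rescale $x$ to
  get $\alpha=1$.

  We claim that $R_x$ depends on all other variables. It depends on the neighbours of~$x$. Suppose it
  depends on~$z$, and let $z'\neq x$ be a neighbour of~$z$. If $z$ is not a neighbour of~$x$, then
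  $R_x$ depends on $z'$ by Lemma~\ref{lem:dep}. If it is, then by~\eqref{eq:T} the coefficient of
  $z^2$ in $R_x$ is $(x+1)/R_z$, which depends on~$z'$. The claim follows by connectedness. Two heads
  would therefore be neighbours, and each would be the head of their pair, which is impossible.
\end{proof}

\begin{lem}\label{lem:mono}
  If $x_j$ is not a head, then $R_j=c_j\prod_i\rho_i$ with $c_j\in\set K^*$, where the product runs
  over the neighbours $x_i$ of~$x_j$. Here $\rho_i=1+x_i$ if $x_i$ is the head, and otherwise
  $\rho_i$ is a nonconstant power of~$x_i$.
\end{lem}
\begin{proof}
  By Theorem~\ref{thm:plane} and Lemma~\ref{lem:head}, the formula holds with a rational function
  $c_j$ that is free of $x_j$ and of its neighbours. If $c_j$ depends on $x_k$, then $\Phi_k$ fixes
  $c_j$ by Lemma~\ref{lem:dep}(a), and $c_j$ depends on all neighbours of $x_k$ by
  Lemma~\ref{lem:dep}(b). By connectedness $c_j$ would depend on~$x_j$. So it is constant.
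\end{proof}

\subsection{Blocks without a Head}

Here all $R_j$ are monomials, and $\Phi_j(x^m)=c_j^{m_j}x^{s_j(m)}$ for a linear reflection
$s_j(m)=m-m_j\gamma_j$, where $\gamma_j\in\set Z^d$ has $j$th coordinate~2. The $s_j$ permute the
steps, which span~$\set Q^d$, so they generate a finite group~$W$. For a $W$-invariant inner product,
$\gamma_j$ is normal to the hyperplane $m_j=0$, and $\langle m,\gamma_j^\vee\rangle=m_j$. In
particular the $\gamma_j$ are linearly independent. We can therefore solve $\xi^{\gamma_j}=c_j$ for
$\xi\in(\set K^*)^d$, and rescaling the variables by $\xi$ makes all $c_j$ equal to~1. The
multiplicities are then constant on $W$-orbits.

The $W$-images of the $\gamma_j$ form a crystallographic root system. It is reduced because its
coroots are primitive integer functionals, and irreducible because the block is connected. Every
coroot is a $W$-image of a coordinate function, so it takes only the values $-1,0,1$ on steps. Hence
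all nonzero steps are minuscule, and $S$ belongs to Family~W up to an additive constant.

\subsection{Blocks with a Head}

Call the head $x$ and the other variables $y_1,\dots,y_{d-1}$, and let $N$ be the set of indices of
the neighbours of~$x$. Expand $xS$ in the monomials $(1+x)^ky^m$, and let $\Omega$ be the set of
exponents $(k,m)$ that occur. By Lemma~\ref{lem:mono}, $\Phi_{y_j}$ permutes $\Omega$ by a linear
reflection $s_j\colon(k,m)\mapsto(k,m)-m_j\gamma_j$. If $m_j\neq0$, this reflection changes the sign
of~$m_j$, changes $m_i$ for every neighbour $y_i$ of~$y_j$, and changes $k$ exactly when $j\in N$.
The form~(T) shows that on~$\Omega$,
\begin{equation}\label{eq:km}
  (k,m_j)\in\{(2,-1),\,(1,1),\,(1,0),\,(0,0)\}\qquad\text{for every }j\in N,
\end{equation}
and that $k=2$ occurs.

Suppose a subset of $\Omega$ is stable under all $s_j$ with $j\notin N$, and that each $m_i$ with
$i\in N$ is constant on it. Then $m_j=0$ on it for all $j\notin N$. Indeed, by induction on the
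distance from~$x$, the variable $y_j$ has a neighbour $y_i$ for which $m_i$ is constant, and $s_j$
would change $m_i$ if $m_j\neq0$.

Applied to the exponents with $k=2$, this shows that there is only one of them, say~$\omega$. Let
$O$ be its orbit under the group generated by the~$s_j$. On any other orbit, \eqref{eq:km} gives
$m_j\geq0$ for $j\in N$. Hence $m_j=0$ there, since $s_j$ changes the sign, and so $m=0$. The other
orbits thus contribute only $c/x+c'$ to~$S$. An exponent with $k=0$ keeps $k=0$ under every~$s_j$,
so $k=1$ on $O\setminus\{\omega\}$.

The affine function $k-1$ is thus the indicator function of $\omega$ on~$O$. By transitivity, every
point of $O$ has an affine indicator function, so $O$ is affinely independent. Each $s_j$ moves some
point of~$O$, and always by~$\pm\gamma_j$. By affine independence it swaps exactly one pair. So $m_j$
is $1$ and $-1$ on this pair and $0$ elsewhere on~$O$. Join the pair by an edge labelled~$y_j$.

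We obtain a connected oriented graph on $O$ whose incidence matrix has the vectors $m$ as its rows.
They span $\set Q^{d-1}$, so the graph has no cycle and is a tree on $d$ vertices. Taking $\omega$ as
the vertex~$0$, we have
\[
  S=\Bigl(1+\frac1x\Bigr)\bigl((1+x)b_0M_0+b_1M_1+\dots+b_{d-1}M_{d-1}\bigr)+\frac cx+c'
\]
with all $b_v\neq0$. The $d$ exponent vectors of the $M_v$ span $\set Q^{d-1}$ and add up to zero, so
they are affinely independent. Rescaling the $y_j$ therefore makes all $b_v$ equal, and $S$ is
equivalent to a member of Family~T. This completes the proof of Theorem~\ref{thm:class}.

\section{Models with Infinite Group}

Call a model with nonnegative real multiplicities \emph{nondegenerate} if its steps are not contained
in a closed half-space through the origin, and some walk in $\set N^d$ leads from the origin to a
point with all coordinates positive. Conditions of this kind are needed. For example, if no first
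step is possible then $f=1$, whatever the group is.

\begin{thm}\label{thm:inf}
  In any dimension, a nondegenerate model with nonnegative multiplicities and an infinite group is
  not D-finite.
\end{thm}

Assume that $f$ is D-finite. By Theorem~\ref{thm:class} and symmetry, it suffices to show that
$\Phi_1\Phi_2$ has finite order.

\subsection{The Survival Probability}

For $\xi\in(0,\infty)^d$, consider the random walk that starts at the origin and takes the step $m$
with probability $a_m\xi^m/S(\xi)$. Its drift $\mu(\xi)$ is the gradient of $\Lambda=\log S$ in the
coordinates $X_i=\log\xi_i$. The function $\Lambda$ is proper and has a positive definite Hessian,
and $\mu$ takes all values in a neighbourhood of~$0$.

The D-finite series $E=1-(1-tS)f$ counts the walks that leave the orthant for the first time with
their last step. So $E(\xi,1/S(\xi))$ is the probability of ever leaving it. If $\mu_k(\xi)>0$, the
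probability that the $k$th coordinate is $-1$ at time $n$ is exponentially small. Any subseries of
$E$ consisting of walks that end with $k$th coordinate $-1$ therefore converges in a complex
neighbourhood of $(\xi,1/S(\xi))$. Hence
\[
  h(\xi)=\xi_1\cdots\xi_d\,\bigl(1-E(\xi,1/S(\xi))\bigr)
\]
is analytic on the open set $U$ where all $\mu_k$ are positive. We need three properties of~$h$.

First, $h>0$ on~$U$. For large $M$, the increments of the random walk have a positive probability of
keeping all coordinates of their partial sums above $-M$ forever. By repeating the walk in the
definition of nondegeneracy, we can first reach a point whose coordinates all exceed~$M$.

Secondly, $h$ satisfies a linear differential equation with polynomial coefficients in each
variable. Indeed, after the birational substitution $t=1/S(x)+\varepsilon$, the function
$x_1\cdots x_d(1-E)$ is still D-finite. Take its equation in~$x_i$, divide by the largest possible
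power of~$\varepsilon$, and put $\varepsilon=0$.

Thirdly, near a point where $\mu_i=0$ and all other $\mu_k$ are positive, $h$ has an analytic
continuation with
\begin{equation}\label{eq:odd}
  h\circ\Phi_i=-h.
\end{equation}
To see this, note that $\Phi_i$ acts on $(0,\infty)^d$, preserves $S$, changes the sign of $\mu_i$,
and fixes the points with $\mu_i=0$. Write $E=E_i+E'$, where $E_i$ collects the walks that end with
$i$th coordinate~$-1$. The function $g(\xi)=\xi_1\cdots\xi_d(1-E'(\xi,1/S(\xi)))$ is analytic near our
point. For $\xi\in U$ nearby, the walk with parameter $\Phi_i\xi$ has $\mu_i<0$ and leaves the orthant
almost surely. So $x_1\cdots x_dE_i(x,1/S(x))$ takes the value $g(\Phi_i\xi)$ at~$\Phi_i\xi$. It takes
the same value at $\xi$, because $x_iE_i(x,t)$ is free of~$x_i$. Thus $h=g-g\circ\Phi_i$, which
gives~\eqref{eq:odd}.

\subsection{The Rotation Number is Constant}

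Fix $\eta=(\xi_3,\dots,\xi_d)$ and let $s_0(\eta)$ be the minimum of $S(\cdot,\cdot,\eta)$. For
$s>s_0(\eta)$, the equation $S=s$ defines a strictly convex oval in the $(X_1,X_2)$-plane. Parametrize
it by the time $\theta$ of the Hamiltonian flow $(\dot X_1,\dot X_2)=(\mu_2,-\mu_1)$, starting at its
top point, with time rescaled so that the period is~1. Let $\tau=\tau(s,\eta)\in(0,1)$ be the time at
which the rightmost point is reached. Then $\tau$ is analytic, and $(\theta,s,\eta)\mapsto\xi$ is a
local analytic diffeomorphism of period 1 in~$\theta$. The maps $\Phi_1$ and $\Phi_2$ preserve
$\Lambda$ and reverse $dX_1\wedge dX_2$, so they reverse the flow. They therefore act as
\[
  \Phi_1\colon\theta\mapsto-\theta,\qquad\Phi_2\colon\theta\mapsto2\tau-\theta.
\]

Choose a point where $\mu_1=\mu_2=0$ and $\mu_k>0$ for all $k\geq3$. Taking small ovals near this
point, we find a nonempty connected open set $V$ of parameters $(s,\eta)$ for which $\mu_k>0$ on the
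whole oval for all $k\geq3$. For these parameters, the arc $0<\theta<\tau$ lies in~$U$. By
\eqref{eq:odd} and repeated reflection at $0$ and~$\tau$, the restriction of $h$ to these arcs extends
to an analytic function $H(\theta,s,\eta)$ on $\set R\times V$. It is odd and $2\tau$-periodic
in~$\theta$, and positive for $0<\theta<\tau$.

Pull the differential equations of $h$ back to $\set R\times V$. The resulting system is invariant
under $\theta\mapsto\theta+1$, and $H$ satisfies it by analytic continuation. Its analytic solutions
form a finite dimensional space over~$\set C$, because they are determined by finitely many Taylor
coefficients at a generic point. So there are \emph{constants} $p_0,\dots,p_r$, not all zero, with
\[
  \sum_{k=0}^r p_kH(\theta+k,s,\eta)=0\qquad\text{on }\set R\times V.
\]
For fixed $(s,\eta)$, the Fourier coefficient of $e^{\mathrm i\pi\theta/\tau}$ in $H$ is nonzero, since
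$\int_0^\tau H\sin(\pi\theta/\tau)\,d\theta>0$. Extracting this coefficient gives
$\sum_kp_ke^{\mathrm i\pi k/\tau}=0$. Hence $\tau$ takes only countably many values on~$V$, and it is
constant there.

\subsection{The Rotation Number is Rational}

Fix a value of $\eta$ that occurs in~$V$. By analyticity $\tau$ is constant for all $s>s_0(\eta)$, so
we may compute it by letting $s\to\infty$. The rationality of this limit is known in the language of
elliptic periods \citep{elveyprice26}. Here is a direct argument.

Put $L=\log s$ and $Y=(X_1,X_2)/L$. We now write $\mu$ for $(\mu_1,\mu_2)$ and regard $\Lambda$ as a
function of $X_1,X_2$. Then $\Lambda(LY)/L$ converges uniformly to $\max_m\langle m,Y\rangle$, where $m$
runs through the projected steps. The rescaled ovals thus converge to the boundary of the bounded
rational polygon $\max_m\langle m,Y\rangle\leq1$. Since they are convex, their arc length measures
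converge as well.

The measure $d\theta$ is proportional to arc length divided by~$|\mu|$. Convexity gives
$\langle\mu,Y\rangle\geq1-\Lambda(0)/L$, so $|\mu|$ stays away from zero. Near the interior of the side
$\langle m,Y\rangle=1$, we have $\mu\to m$. In the limit, $d\theta$ is therefore proportional to the
measure given on each side by arc length divided by~$|m|$. This measure assigns a rational mass to every
arc with rational endpoints.

At the top point of the oval, $Y_2$ tends to the maximum of $Y_2$ on the polygon, which is a positive
rational number. At this point we also have $\xi_1^2=R_1(\xi_2,\eta)\sim c\,\xi_2^{\,j}$ for some $c>0$
and $j\in\set Z$, so $2Y_1-jY_2\to0$. Hence the top point tends to a rational point, and so does the
rightmost point. It follows that $\tau\in\set Q$.

Some power of $\Phi_1\Phi_2$ is thus the identity on all ovals with parameters in~$V$. They fill an open
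subset of $\set R^d$, so this power is the identity. Theorem~\ref{thm:inf} is proved.

\section{A Model with Group D12}\label{sec:counter}

In the quarter plane, every model with a finite group is D-finite, also for complex multiplicities.
For orders up to~8 this is due to \cite{kauers15}. By Theorem~\ref{thm:class}, the remaining models are
obtained from their three models with group D10 by rescaling and adding a zero step, so they are
algebraic by \cite{bernardi21}. In the octant, consider the model with step polynomial
\begin{equation}\label{eq:model}
  S=z\Bigl(1+x+y+\frac1{xy}\Bigr)+\frac1z\Bigl(xy+\frac1x+\frac1y\Bigr).
\end{equation}
It is nondegenerate, and $R_x=1/y$, $R_y=1/x$. So its blocks are $\{x,y\}$ and $\{z\}$, and its group is
$\mathfrak S_3\times\set Z_2$, the dihedral group D12. It is one of the 170 models of \cite{bacher16}.
The asymptotic exponents they guess for it are rational, and so give no obstruction to D-finiteness.

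\begin{thm}\label{thm:counter}
  For the model \eqref{eq:model}, the series $b(t)=f(1,1,0,t)$, which counts the walks ending on the
  plane $z=0$, is not D-finite. For every $d\geq3$ there is a nondegenerate model with multiplicities
  in $\{0,1\}$ and a finite group whose generating function is not D-finite, not even with respect to
  $t$ alone.
\end{thm}

We compute $b$ modulo~2 and show that no D-finite integer series has this reduction. The idea of
disproving D-finiteness by parity is taken from \cite{garrabrant17}.

\subsection{The Series Modulo 2}

Exchanging the first two coordinates is an involution on the walks counted by~$b$. Its fixed points are
the walks that use only the steps $(0,0,1)$, $(-1,-1,1)$, $(1,1,-1)$. Hence $b\equiv F(1,0)\bmod2$, where
$F(u,z)\in\set F_2[u,z][[t]]$ is the reduced generating function of the quarter plane model
$\{\uparrow,\nwarrow,\searrow\}$. We compute it by the iterated kernel method, which \cite{mishna09}
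applied to this model in characteristic zero. Over $\set F_2$, the functional equation reads
\begin{equation}\label{eq:kernel}
  \bigl(uz+t(u^2+z^2+uz^2)\bigr)F(u,z)=uz+K(u)+tz^2F(0,z),\qquad K(u)=tu^2F(u,0).
\end{equation}

Work in $\set F_2((q))$ with $t=q/(1+q^2)$, and put $[n]=t(q^n+q^{-n})$. Then $[1]=1$ and
\[
  [n-1]+[n+1]=[n]/t,\qquad[n-1][n+1]=[n]^2+1,
\]
whence $[n][n+1]=t([n]^2+[n+1]^2+1)$. For $n\geq1$, the series
\[
  u_n=\frac1{[n]^2},\qquad z_n=\frac1{[n][n+1]}
\]
lie in $\set F_2[[q]]$ and tend to zero. By the last identity, the left hand side of \eqref{eq:kernel}
vanishes at $(u_n,z_n)$ and at $(u_{n+1},z_n)$. Adding the two equations gives
$K(u_n)+K(u_{n+1})=(u_n+u_{n+1})z_n$. We sum over $n\geq1$ and use $u_1=1$ to get
\[
  tF(1,0)=z_1+\sum_{n\geq2}u_n(z_{n-1}+z_n).
\]
Now $z_{n-1}+z_n=1/(t([n]^2+1))$, which implies $u_n(z_{n-1}+z_n)=z_{n-1}+z_n+u_n/t$. The terms $z_n$
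cancel, and we are left with $t^2F(1,0)=\sum_{n\geq2}u_n$. As $t^2u_n=q^{2n}/(1+q^{4n})$, the integer
series $g(q)=t^2+t^4b(t)$ satisfies
\begin{equation}\label{eq:lambert}
  g(q)\equiv\sum_{n\geq1}\frac{q^{2n}}{1+q^{4n}}\equiv\sum_{n\geq1}\ \sum_{m\geq1\text{ odd}}q^{2nm}\pmod2.
\end{equation}
For odd $N$, the coefficient of $q^{2N}$ in $g$ has the parity of the number of divisors of~$N$. It is
therefore odd exactly when $N$ is a square.

\subsection{An Obstruction to D-Finiteness}

The following lemma rests on divided derivatives, a standard tool in positive characteristic
\citep{matzat03}.

\begin{lem}\label{lem:mod2}
  Let $g=\sum g_nq^n\in\set Z[[q]]$ satisfy a linear differential equation of order $r$ with polynomial
  coefficients. Then for every $k$, the reductions modulo~2 of the sections
  $\sum_{n\equiv c\bmod2^k}g_nq^n$, $0\leq c<2^k$, span a space of dimension at most $r$
  over~$\set F_2(q)$.
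\end{lem}
\begin{proof}
  The equation can be taken over~$\set Q[q]$. So any $r+1$ of the integer series
  $q^jg^{(j)}/j!=\sum_n\binom njg_nq^n$ satisfy a linear relation over $\set Z[q]$, and we can divide it
  by a power of~2 to make it nontrivial modulo~2. Their reductions thus span a space of dimension at
  most~$r$. For $j<2^k$, the function $n\mapsto\binom nj\bmod2$ has period~$2^k$, and the matrix
  $(\binom nj)_{0\leq n,j<2^k}$ is unitriangular. Hence every section lies in this space.
\end{proof}

If $b$ were D-finite, so would be the series $g$ in~\eqref{eq:lambert}. Let $k\geq4$ and
$c\equiv2\bmod16$. The reduced section for $c$ is the sum of $q^{2m^2}$ over all $m>0$ with
$2m^2\equiv c\bmod2^k$. This sum is infinite, because every integer congruent to 1 modulo~8 is a square
modulo every power of~2. These $2^{k-4}$ series have disjoint supports, and the gaps in the union of their
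supports tend to infinity. They are therefore linearly independent over~$\set F_2[q]$. For large $k$ this
contradicts Lemma~\ref{lem:mod2}, so $b$ is not D-finite.

For $d>3$, multiply \eqref{eq:model} by $\prod_{k=4}^d(x_k+1/x_k)$. The model remains nondegenerate, and
its group is $\mathrm{D12}\times\set Z_2^{d-3}$. The number of walks of length $2n$ that end with
$z=x_4=\dots=x_d=0$ is the coefficient of $t^{2n}$ in the even series $b$, times the $(d-3)$rd power of the
$n$th Catalan number. This factor is hypergeometric, so the generating function of these walks is not
D-finite either.

Finally, a differential equation in $t$ for $f$ would give one for each specialization of $x_1,\dots,x_d$.
It suffices to specialize one variable at a time, cancelling common factors of the coefficients beforehand.
This proves Theorem~\ref{thm:counter}.

\subsection{Further Models}

Counterexamples need not have several blocks. In Family~W take the root system $A_6$ with the roots
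$e_0-e_1$, $e_0-e_2$ and $e_j-e_0$ for $j=3,\dots,6$. The minuscule weights correspond to the proper
nonempty subsets of $\{0,\dots,6\}$. Give multiplicity 1 to the subsets of sizes 1, 4, and~6, and 0 to the
others. The 2-group generated by $(1\,2)$ and $(3\,4\,5\,6)$ acts on the walks. The only steps it fixes are
$\{0\}$, $\{3,4,5,6\}$ and $\{1,\dots,6\}$, and they again form the model $\{\searrow,\uparrow,\nwarrow\}$.
The series counting walks that end with the last four coordinates zero is thus congruent to $b$ modulo~2.
So this model, whose group is~$\mathfrak S_7$, is not D-finite.

For nondegenerate models with nonnegative multiplicities, Theorems~\ref{thm:class} and~\ref{thm:inf} confine
the D-finite ones to those built from the Families W, T, and~P. We have not determined which of these are
D-finite, and Theorem~\ref{thm:inf} says nothing about specializations such as $f(0,\dots,0,t)$. In
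particular, the parity argument gives no information on the three-dimensional Kreweras model
$xyz+1/x+1/y+1/z$. Is a nondegenerate model of Family~W with $d\geq3$ D-finite only when the $\gamma_i$ form
a system of simple roots?

\end{document}
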